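\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{problem}{Problem}
\newtheorem*{question}{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\M}{\mathcal{M}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Periodic data determine the Anosov property on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a $C^{1+\alpha}$ surface diffeomorphism is Anosov if it is topologically conjugate to an Anosov diffeomorphism and has the same Lyapunov exponents at corresponding periodic orbits. No regularity is required of the conjugacy, and the Anosov model is arbitrary. For area-preserving maps, the conjugacy can be replaced by a homotopy. Both results come from a criterion which holds in every dimension. It also shows that a volume-preserving diffeomorphism is Anosov if and only if its Lyapunov exponents never vanish and the sum of the positive ones depends continuously on the invariant measure.
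\end{abstract}

\maketitle

\section{Introduction}

Periodic orbits are the most accessible part of a dynamical system, and their Lyapunov exponents are the simplest invariants of smooth conjugacy. We refer to these exponents as the \emph{periodic data}. A classical theorem of de la Llave, Marco and Moriy\'on \cite{LMM,Llave} states that in dimension two there are no further invariants: a topological conjugacy between $C^\infty$ Anosov diffeomorphisms of $\T^2$ is smooth as soon as it preserves the periodic data.

That theorem assumes that \emph{both} maps are Anosov, and the Anosov property is not invariant under topological conjugacy. It can be destroyed by slowing down a fixed point \cite{Katok79} or by creating a cubic tangency \cite{Enrich}. Answering a question of Katok, Gogolev \cite{Gogolev} showed that it is not even invariant under H\"older conjugacy. One is thus led to ask whether the periodic data detect the loss of hyperbolicity.

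\begin{problem}
Let $f$ be a diffeomorphism which is topologically conjugate to an Anosov diffeomorphism $g$, with the same periodic data. Must $f$ be Anosov?
\end{problem}

The available results need additional hypotheses. Castro, Oliveira and Pinheiro \cite{COP} obtain hyperbolicity from periodic orbits in the presence of a dominated splitting. If the conjugacy is H\"older, then $Df$ is a H\"older cocycle over $g$, and one may apply the criteria of Velozo Ruiz \cite{Velozo}, DeWitt and Gogolev \cite{DG}, or Bochi and Mart\'inez Ramos \cite{BM}. These ask for fiber bunching or for periodic data with small oscillation. If the conjugacy is merely continuous, then so is the cocycle, and no such criterion can hold. Indeed, Bochi \cite{Bochi} constructed continuous cocycles over subshifts of finite type which are not uniformly hyperbolic, although all invariant measures have the same nonzero exponents. A solution of the problem must therefore use that the cocycle is the derivative of the base map.

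We solve the problem for surfaces. Throughout, manifolds are closed and connected, $0<\alpha\le1$, and $\lambda_1\ge\dots\ge\lambda_d$ denote the Lyapunov exponents.

\begin{theorem}\label{t.surface}
Let $f$ and $g$ be $C^{1+\alpha}$ surface diffeomorphisms and let $h$ be a homeomorphism with $h\circ f=g\circ h$. Suppose that
\begin{equation}\label{e.data}
\lambda_i(f,p)=\lambda_i(g,h(p))\quad\text{for every $i$ and every periodic point $p$ of $f$.}
\end{equation}
If $g$ satisfies Axiom A, then so does $f$. If $g$ is Anosov, then so is $f$; in this case $h$ is $C^\infty$ whenever $f$ and $g$ are.
\end{theorem}

For area-preserving maps we do not need a conjugacy. By a theorem of Franks \cite{Franks}, if $f$ is homotopic to an Anosov diffeomorphism $g$ of $\T^2$, then there is a continuous surjection $h$, homotopic to the identity, with $h\circ f=g\circ h$. This map marks the periodic orbits of $f$ by those of $g$.

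\begin{theorem}\label{t.homotopy}
Let $f$ and $g$ be homotopic $C^2$ diffeomorphisms of $\T^2$, where $f$ preserves area and $g$ is Anosov, and let $h$ be as above. Suppose that $\lambda_1(f,p)=\lambda_1(g,h(p))$ for every hyperbolic periodic point $p$ of $f$. Then $f$ is Anosov and $h$ is a homeomorphism. If, moreover, $g$ preserves area and both maps are $C^\infty$, then $h$ is $C^\infty$.
\end{theorem}

Nothing is assumed here about elliptic or parabolic orbits. Their absence is part of the conclusion.

Both theorems follow from a hyperbolicity criterion, Theorem~\ref{t.criterion}, which is valid in every dimension. Let us state another of its consequences. For an invariant probability measure $\mu$, put
\begin{equation}
\lambda^+(\mu)=\int\sum_i\max\{\lambda_i(x),0\}\,d\mu(x).
\end{equation}
The \emph{measure center} of a compact invariant set is the closure of the union of the supports of its invariant measures.

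\begin{theorem}\label{t.continuity}
Let $\Lambda$ be a locally maximal compact invariant set of a $C^{1+\alpha}$ diffeomorphism $f$. The measure center of $\Lambda$ is a hyperbolic set if and only if the following two conditions hold:
\begin{enumerate}
\item no ergodic measure on $\Lambda$ has a zero Lyapunov exponent;
\item $\lambda^+$ is weak$^*$ continuous on the set of invariant measures on $\Lambda$.
\end{enumerate}
In particular, a volume-preserving $C^{1+\alpha}$ diffeomorphism is Anosov if and only if these conditions hold on the whole manifold.
\end{theorem}

In dimension three and higher we do not solve the problem in full. We show that a vanishing exponent is the only possible obstruction.

\begin{theorem}\label{t.higher}
Let $f$ be a $C^{1+\alpha}$ diffeomorphism in any dimension, and let $h$ be a topological conjugacy from $f$ to a transitive Anosov diffeomorphism $g$ satisfying \eqref{e.data}. Then either $f$ is Anosov, or some ergodic measure of $f$ has a zero exponent. The second alternative does not occur if $h^{-1}$ is H\"older.
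\end{theorem}

The proof uses the following device, due to DeWitt and Gogolev \cite{DG} and developed for general Schur-convex functionals of the singular values in \cite{BM}. Invariant measures give uniform \emph{upper} bounds for the growth of a cocycle. If an orbit segment grows much less than these bounds allow, and if it can be inserted in a periodic orbit of proportional length, then that orbit has an exponent which is too small. In those papers the periodic orbit is supplied by the hyperbolicity of the base, which is exactly what we have to prove. Our way around this is to place the segment on a typical orbit and enlarge it to the \emph{last} scale at which the loss of growth is still visible. At all larger scales the loss is small, and this gives enough nonuniform hyperbolicity to close the segment in the manner of Katok \cite{Katok80}.

\medskip
\noindent\textsc{Organization of the paper.} Section~\ref{s.prelim} collects known facts about Lyapunov exponents. The criterion is stated and proved in Section~\ref{s.criterion}, and the theorems above are deduced in Section~\ref{s.applications}. Section~\ref{s.questions} contains two questions. The closing lemma that we need is proved in Appendix~\ref{s.closing}.

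\section{Sums of Lyapunov exponents}\label{s.prelim}

\subsection{Semicontinuity}

Let $f$ be a $C^{1+\alpha}$ diffeomorphism of a $d$-dimensional Riemannian manifold $M$, and let $\Lambda$ be a compact invariant set. We write $\M(\Lambda)$ for the set of invariant probability measures on $\Lambda$, with the weak$^*$ topology, and $S_n\varphi$ for the Birkhoff sums of a function $\varphi$. For $0\le k\le d$, define
\begin{equation}
F^k_n(x)=\log\norm{\wedge^kDf^n_x},\qquad s_k(\mu)=\inf_{n\ge1}\frac1n\int F^k_n\,d\mu .
\end{equation}
Each sequence $(F^k_n)_n$ is subadditive, and $s_k(\mu)=\int(\lambda_1+\dots+\lambda_k)\,d\mu$. The functions $s_k$ are upper semicontinuous, being infima of continuous functions. The functions $s_0=0$ and $s_d$ are continuous.

Every continuous affine function $\Phi$ on $\M(\Lambda)$ is a uniform limit of functions $\mu\mapsto\int\varphi\,d\mu$ with $\varphi\in C(\Lambda)$; see \cite[Proposition~4.5]{Phelps}. In particular $\Phi$, like $s_k$ and $\lambda^+$, is obtained by integration over the ergodic decomposition. Linear inequalities between these functions need only be checked on ergodic measures.

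\subsection{Two known results}

The first is the semi-uniform ergodic theorem of Schreiber \cite{Schreiber} and Sturman and Stark \cite{SS}; see also \cite[Theorem~A.3]{Morris}.

\begin{prop}\label{p.semiuniform}
Let $(G_n)$ be a subadditive sequence of continuous functions on $\Lambda$. If $\lim\frac1n\int G_n\,d\mu<0$ for every $\mu\in\M(\Lambda)$, then $\sup_n\max_\Lambda G_n<\infty$.
\end{prop}

An ergodic measure is \emph{hyperbolic} if it has no zero exponent, and its \emph{index} is then the number of its positive exponents. The second result is Katok's periodic approximation theorem \cite{Katok80}; for the convergence of all exponents see \cite{WS,ACW}.

\begin{prop}\label{p.katok}
Let $\mu$ be a hyperbolic ergodic measure. Every neighborhood of $\supp\mu$ contains a sequence of hyperbolic periodic orbits whose invariant measures converge to $\mu$ and whose exponents converge to those of $\mu$.
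\end{prop}

If $\mu$ is carried by a locally maximal set $\Lambda$, these orbits can be taken in $\Lambda$.

\section{A criterion for hyperbolicity}\label{s.criterion}

\subsection{Statement of the criterion}

\begin{theorem}\label{t.criterion}
Let $\Lambda$ be a locally maximal compact invariant set of a $C^{1+\alpha}$ diffeomorphism, and let $0\le u\le d$. Suppose that there is a continuous affine function $\Phi$ on $\M(\Lambda)$ such that:
\begin{enumerate}
\item[(a)] $s_u\le\Phi$ on $\M(\Lambda)$;
\item[(b)] $s_u+s_k<2\Phi$ on $\M(\Lambda)$, for each $k\in\{u-1,u+1\}\cap[0,d]$;
\item[(c)] $s_u(\mu)=\Phi(\mu)$ for every hyperbolic ergodic $\mu\in\M(\Lambda)$ of index $u$.
\end{enumerate}
Then the closure $H_u$ of the union of the supports of the measures in \textup{(c)} is a hyperbolic set.
\end{theorem}

The rest of this section is devoted to the proof.

\subsection{The defect of an orbit segment}

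We first fix the constants. The functions $2\Phi-s_u-s_k$ in (b) are positive and lower semicontinuous, so they are bounded below by $4\chi$ for some $\chi>0$.

Since $Df$ is $\alpha$-H\"older, a telescoping sum gives a constant $B\ge2$, depending only on $f$, with the following property. If $\ell\ge1$ and $d(f^iy,f^iy')\le\xi$ for $0\le i\le\ell$, then
\begin{equation}\label{e.holder}
\bigl|e^{F^u_\ell(y)}-e^{F^u_\ell(y')}\bigr|\le B^\ell\xi^\alpha\qquad\text{and}\qquad e^{F^u_\ell(y)}\ge B^{-\ell}.
\end{equation}
Choose an integer $K\ge3$ with $\alpha\chi(K-2)\ge6\log B$, and put
\begin{equation}\label{e.constants}
\beta=\frac{\alpha\chi}{10},\qquad\kappa=\frac{\beta}{30},\qquad\varepsilon=\frac{\kappa}{6K}.
\end{equation}
Next, choose $\varphi\in C(\Lambda)$ such that
\begin{equation}\label{e.phi}
\Phi(\mu)<\int\varphi\,d\mu<\Phi(\mu)+\varepsilon\qquad\text{for all }\mu\in\M(\Lambda).
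\end{equation}
By Proposition~\ref{p.semiuniform}, there is $C>0$ such that on $\Lambda$, for all $n\ge0$ and for $k$ as in (b),
\begin{align}
F^u_n&\le S_n\varphi+C,\label{e.upper1}\\
F^u_n+F^k_n&\le2S_n\varphi-4\chi n+C.\label{e.upper2}
\end{align}

At an Oseledets regular point $x\in\Lambda$ with $u$ positive and $d-u$ negative exponents, we have a splitting $T_xM=E^u_x\oplus E^s_x$. Write
\[
J_n(x)=|\det(Df^n|E^u_x)|,\qquad\psi=\varphi-\log J_1 .
\]
The function $\psi$ is bounded. Let $R$ be the invariant set of those regular points at which the forward and backward Birkhoff averages of $\psi$ converge to numbers smaller than $\varepsilon$. By (c) and \eqref{e.phi}, the set $R$ has full measure for every measure in (c).

\begin{definition}
For $x\in R$ and integers $i\le j$, the \emph{defect} of the interval $[i,j]$ is
\[
\Delta_x[i,j]=\sum_{t=i}^{j-1}\psi(f^tx)=S_{j-i}\varphi(f^ix)-\log J_{j-i}(f^ix).
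\]
\end{definition}

The defect is additive. Since $\log J_n\le F^u_n$, inequality \eqref{e.upper1} gives
\begin{equation}\label{e.monotone}
\Delta_x[i,j]\ge-C,\qquad\text{and so}\qquad\Delta_x[i,j]\le\Delta_x[i',j']+2C\ \text{ if }[i,j]\subseteq[i',j'].
\end{equation}
A segment with small defect is hyperbolic, in the following sense. Denote by $Q^n_y$ the map induced by $Df^n_y$ on the quotient $TM/E^u$, which we identify with $(E^u)^\perp$.

\begin{lemma}\label{l.rates}
For $y\in R$ and $n\ge0$, the norms of $(Df^n|E^u_y)^{-1}$ and $Q^n_y$ are at most $\exp(C-4\chi n+2\Delta_y[0,n])$.
\end{lemma}

\begin{proof}
We omit the point $y$. From \eqref{e.upper2} and $F^u_n\ge\log J_n$ we obtain
\[
F^k_n-\log J_n\le C-4\chi n+2\Delta[0,n].
\]
If $u>0$, the least singular value of $Df^n|E^u$ is at least $J_n/\norm{\wedge^{u-1}Df^n}$. If $u<d$ and $v\perp E^u$ is a unit vector, then $J_n\,|Q^nv|\le\norm{\wedge^{u+1}Df^n}$. The two bounds follow.
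\end{proof}

\subsection{Good points}

\begin{definition}
A point $x\in R$ is \emph{$D$-good} if $\Delta_x[-n,n]\le\beta n+D$ for all $n\ge0$. It is \emph{good} if it is $2C$-good.
\end{definition}

The next lemma says that the $D$-good points form a Pesin block.

\begin{lemma}\label{l.pesin}
For each $D$ there is $C_D$ such that, if $x$ is $D$-good, $y=f^ix$ and $n\ge0$, then:
\begin{enumerate}
\item the projections of the splitting $E^u_y\oplus E^s_y$ have norms at most $C_De^{4\beta|i|}$;
\item $\norm{Df^n|E^s_y}$ and $\norm{Df^{-n}|E^u_y}$ are at most $C_De^{6\beta|i|}e^{-3\chi n}$;
\item $F^u_n(x)\le\log J_n(x)+C_D$.
\end{enumerate}
\end{lemma}

\begin{proof}
In this proof, $\lesssim$ hides factors independent of $x$, $i$ and $n$. By \eqref{e.monotone}, the intervals $[i,i+n]$ and $[i-n,i]$ have defect at most $\beta(|i|+n)+D+2C$. Hence Lemma~\ref{l.rates} gives
\begin{equation}\label{e.three}
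\norm{(Df^n|E^u_y)^{-1}},\ \norm{Q^n_y},\ \norm{Df^{-n}|E^u_y}\ \lesssim\ e^{2\beta|i|}e^{-(4\chi-2\beta)n}.
\end{equation}

Let $v\in E^s_y$, and write $Df^nv=a_n+b_n$ with $a_n\in E^u$ and $b_n\perp E^u$. Then $b_n=Q^n_yb_0$ and $a_{n+1}=Df\,a_n+P\,Df\,b_n$, where $P$ is the orthogonal projection on $E^u$. Since $a_n\to0$, estimate \eqref{e.three} shows that $Df^{-n}a_n\to0$. Therefore
\[
a_0=-\sum_{n\ge0}Df^{-(n+1)}P\,Df\,b_n .
\]
Applying \eqref{e.three} twice to each term, we get
\begin{equation}\label{e.angle}
|v|\lesssim e^{4\beta|i|}|b_0|.
\end{equation}
A vector and its stable component have the same orthogonal projection on $(E^u)^\perp$, so (1) follows. Using \eqref{e.angle} at the point $f^ny$, we find
\[
|Df^nv|\lesssim e^{4\beta(|i|+n)}|b_n|\lesssim e^{6\beta|i|}e^{-(4\chi-6\beta)n}|v|.
\]
As $6\beta\le\chi$, this and \eqref{e.three} prove (2).

For (3), join orthonormal bases of $E^u_x$ and $E^s_x$. By (1), it suffices to estimate $\wedge^uDf^n_x$ on wedge products of these basis vectors. If such a product has $j$ stable factors, its image has norm at most
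\[
J_n(x)\,\norm{(Df^n|E^u_x)^{-1}}^j\,\norm{Df^n|E^s_x}^j\lesssim J_n(x).\qedhere
\]
\end{proof}

Good points are found by a maximal inequality.

\begin{lemma}\label{l.maximal}
Let $x\in R$ and $N\ge1$, and suppose that $\Delta_x[-m,m]\le\kappa m$ for all $m\ge3N$. Then each of the intervals $[N,2N]$ and $[-2N,-N]$ contains an integer $t$ such that $f^tx$ is good.
\end{lemma}

\begin{proof}
The two cases are symmetric. Suppose that for every integer $t\in[N,2N]$ there is an interval $I_t=[t-n_t,t+n_t]$, with $n_t\ge1$, whose defect exceeds $\beta n_t+2C$. If $n_t\ge N$, then $I_t\subseteq[-3n_t,3n_t]$, and \eqref{e.monotone} bounds this defect by $3\kappa n_t+2C$, which is impossible. Hence every $I_t$ lies in $[-3N,3N]$.

By the Vitali covering lemma, there are $q\ge1$ disjoint intervals $I_t$ whose triples contain all integers of $[N,2N]$. Their radii satisfy $\sum(6n_t+1)\ge N$, so $\sum n_t\ge N/7$. The rest of $[-3N,3N]$ consists of at most $q+1$ intervals, each of defect at least $-C$. Thus
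\[
3\kappa N\ge\Delta_x[-3N,3N]\ge\frac{\beta N}{7}+2Cq-C(q+1)\ge\frac{\beta N}{7},
\]
contradicting \eqref{e.constants}.
\end{proof}

\subsection{Closing segments between good points}

Let $y$ belong to the orbit of a good point. By Lemma~\ref{l.pesin}, the formulas
\[
\sum_{n\ge0}e^{4\chi n}|Df^{-n}v|^2\quad(v\in E^u_y),\qquad\sum_{n\ge0}e^{4\chi n}|Df^nv|^2\quad(v\in E^s_y)
\]
define the squares of Euclidean norms on $E^u_y$ and $E^s_y$. Choose, measurably in $y$, a \emph{frame} $L_y\colon\R^u\times\R^{d-u}\to T_yM$ which maps the two factors isometrically onto these normed spaces. We give $\R^u\times\R^{d-u}$ the maximum of the two Euclidean norms. Then
\begin{equation}\label{e.blocks}
L_{fy}^{-1}\,Df_y\,L_y=A^u_y\oplus A^s_y,\qquad\norm{(A^u_y)^{-1}}\le e^{-2\chi},\qquad\norm{A^s_y}\le e^{-2\chi}.
\end{equation}
Moreover, there is $C_1$ such that
\begin{equation}\label{e.frames}
\norm{L_{f^ix}}\le2\quad\text{and}\quad\bigl\lVert L_{f^ix}^{-1}\bigr\rVert\le C_1e^{10\beta|i|}\qquad\text{for every good }x.
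\end{equation}
In particular, the frames of good points lie in a compact subset of the frame bundle of $M$. Fix a metric on this bundle, and call two good points \emph{$\delta$-close} if their frames are at distance less than $\delta$.

\begin{definition}
A \emph{$\delta$-cycle} is a family $(y_i)_{i\in\Z/T\Z}$ of points of $R$, together with a nonempty set $\mathcal J\subseteq\Z/T\Z$ of \emph{jumps}, such that $y_i=fy_{i-1}$ for $i\notin\mathcal J$, while for $i\in\mathcal J$ the points $y_i$ and $fy_{i-1}$ are good and $\delta$-close. We write $\rho(i)$ for the distance from $i$ to $\mathcal J$ in $\Z/T\Z$.
\end{definition}

\begin{lemma}\label{l.closing}
There is $\delta>0$ such that, for every $\delta$-cycle, there is a hyperbolic periodic point $p\in\Lambda$ of index $u$ with $f^Tp=p$ and
\[
d(f^ip,y_i)\le e^{-\chi\rho(i)}\qquad\text{for all }i.
\]
\end{lemma}

This is a version of Katok's closing lemma. Since the exponential rate matters for us, we prove it in Appendix~\ref{s.closing}.

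Let $R'$ be the set of $x\in R$ with the following recurrence property: for every good point $y$ in the orbit of $x$, there are $j_k\to+\infty$ such that $f^{j_k}y$ is good and $L_{f^{j_k}y}\to L_y$. This set is invariant. By the Poincar\'e recurrence theorem, applied with a countable basis of the frame bundle, it has full measure for every measure in (c). Hence $H_u\subseteq\overline{R'}$.

\subsection{Proof of Theorem~\ref{t.criterion}}

The main step is a uniform bound for the defect.

\begin{prop}\label{p.defect}
There is $n_0$ such that $\Delta_x[-n,n]<\kappa n$ for all $x\in R'$ and $n\ge n_0$.
\end{prop}

\begin{proof}
Suppose not. Then there are $x_k\in R'$ and $n_k\to\infty$ with $\Delta_{x_k}[-n_k,n_k]\ge\kappa n_k$. For fixed $k$, the ratio $\Delta_{x_k}[-m,m]/m$ tends to a limit smaller than $2\varepsilon<\kappa$. We may thus take $n_k$ to be the largest integer with this property:
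\begin{equation}\label{e.last}
\Delta_{x_k}[-n_k,n_k]\ge\kappa n_k,\qquad\Delta_{x_k}[-m,m]<\kappa m\quad\text{for all }m>n_k.
\end{equation}
By Lemma~\ref{l.maximal}, there are integers
\[
a_k,b_k\in[Kn_k,2Kn_k],\qquad c_k\in[n_k,2n_k]
\]
such that $f^{-a_k}x_k$, $f^{b_k}x_k$ and $f^{-c_k}x_k$ are good.

\emph{Closing the segments.} Take $\delta$ from Lemma~\ref{l.closing}. After passing to a subsequence, the points $f^{-a_k}x_k$ are pairwise $\delta/2$-close, and so are the points $f^{b_k}x_k$. Put $z=f^{b_1}x_1$. Since $x_1\in R'$, there is $m_0\ge1$ such that $f^{m_0}z$ is good and $\delta/2$-close to $f^{-a_1}x_1$. Note that $z$ and $m_0$ do not depend on $k$.

From now on $k$ is large, and we omit it from the notation. The sequence
\[
f^{-a}x,\ \dots,\ f^{b-1}x,\ z,\ \dots,\ f^{m_0-1}z
\]
is a $\delta$-cycle with two jumps, of length $T=a+b+m_0\le5Kn$. Index it so that $y_0=x$. Lemma~\ref{l.closing} gives a hyperbolic periodic point $p\in\Lambda$ of index $u$ such that $f^Tp=p$ and
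\begin{equation}\label{e.close}
d(f^ip,f^ix)\le e^{-\chi(K-2)n}\qquad\text{for }|i|\le2n.
\end{equation}

\emph{Transferring the defect.} Put $y=f^{-c}x$, $q=f^{-c}p$ and $\ell=c+n\le3n$. By \eqref{e.monotone} and \eqref{e.last}, we have $\Delta_x[-c,n]\ge\kappa n-C$. Since $y$ is good, Lemma~\ref{l.pesin}(3) yields
\[
F^u_\ell(y)\le S_\ell\varphi(y)-\kappa n+O(1).
\]
By \eqref{e.close} and the choice of $K$, we may apply \eqref{e.holder} to $y$ and $q$ with $\xi^\alpha\le B^{-6n}$. This gives $F^u_\ell(q)\le F^u_\ell(y)+\log2$. Furthermore, $S_\ell\varphi(q)=S_\ell\varphi(y)+o(n)$, because $\varphi$ is uniformly continuous. On the remaining $T-\ell$ iterates of $q$ we use the upper bound \eqref{e.upper1}. Altogether,
\[
F^u_T(q)\le F^u_\ell(q)+F^u_{T-\ell}(f^\ell q)\le S_T\varphi(q)-\kappa n+o(n).
\]
Let $\nu$ be the invariant measure on the orbit of $q$. For large $k$, by \eqref{e.constants} and \eqref{e.phi},
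\[
s_u(\nu)\le\frac{F^u_T(q)}{T}\le\int\varphi\,d\nu-\frac{\kappa}{5K}+o(1)<\int\varphi\,d\nu-\varepsilon<\Phi(\nu).
\]
Since $\nu$ is hyperbolic of index $u$, this contradicts (c).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.criterion}]
By Proposition~\ref{p.defect}, every point of $R'$ is $D$-good with $D=2n_0\sup|\psi|$. Lemma~\ref{l.pesin}, with $i=0$, shows that on $R'$ the invariant splitting $E^u\oplus E^s$ has angles bounded away from zero and satisfies uniform hyperbolic estimates. These estimates pass to limits, so $\overline{R'}$ is a hyperbolic set. It contains $H_u$.
\end{proof}

\section{Applications of the criterion}\label{s.applications}

\subsection{Continuity of the exponents}

\begin{proof}[Proof of Theorem~\ref{t.continuity}]
If the measure center is hyperbolic, then (1) is clear. Condition (2) holds because $\lambda^+$ is the integral of the continuous function $\log|\det(Df|E^u)|$.

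Conversely, assume (1) and (2), and take $\Phi=\lambda^+$. For a hyperbolic ergodic measure we have $s_k\le\lambda^+$, with equality exactly when $k$ is the index. Thus the hypotheses of Theorem~\ref{t.criterion} hold for every $u$. The measure center is $H_0\cup\dots\cup H_d$, so it is hyperbolic. If $f$ preserves volume, the measure center of $M$ is $M$.
\end{proof}

\begin{remark}
Continuity cannot be replaced by a uniform gap around zero. Cao, Luzzatto and Rios \cite{CLR} give a horseshoe with an internal tangency on which the exponents of all invariant measures are bounded away from zero.
\end{remark}

\subsection{Topological conjugacies}

Here the marking by $h$ provides the continuity.

\begin{lemma}\label{l.marked}
Let $f$ be $C^{1+\alpha}$, and let $h$ be a topological conjugacy from $f$ to an Axiom A diffeomorphism $g$ satisfying \eqref{e.data}. Let $\Omega$ be a basic set of $g$. If every ergodic measure of $f$ on $\Lambda=h^{-1}(\Omega)$ is hyperbolic, then $\Lambda$ is a hyperbolic set.
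\end{lemma}

\begin{proof}
The set $\Lambda$ is locally maximal. Its periodic points are dense, so it equals its measure center. Consider the continuous function $\phi=\log|\det(Dg|E^u_g)|\circ h$ on $\Lambda$. By \eqref{e.data}, the identity $\lambda^+(\mu)=\int\phi\,d\mu$ holds for periodic measures. It extends to ergodic measures by Proposition~\ref{p.katok}, and then to all of $\M(\Lambda)$. So $\lambda^+$ is continuous, and Theorem~\ref{t.continuity} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.surface}]
Let $\Omega$ be a basic set of $g$ and $\Lambda=h^{-1}(\Omega)$. If $\Omega$ is a periodic orbit, then $\Lambda$ is hyperbolic by \eqref{e.data}. Otherwise $\Omega$ is of saddle type, and there is $c>0$ such that $\lambda_1\ge c$ and $\lambda_2\le-c$ on every periodic orbit in $\Lambda$.

Periodic measures are dense among the invariant measures of a basic set \cite{Sigmund}. Through $h$, they are dense in $\M(\Lambda)$ as well. The functions $\lambda_1=s_1$ and $-\lambda_2=s_1-s_2$ are upper semicontinuous, so both are at least $c$ on all of $\M(\Lambda)$. By Lemma~\ref{l.marked}, $\Lambda$ is hyperbolic.

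The nonwandering set of $f$ is the union of these sets $\Lambda$, so $f$ satisfies Axiom A. If $g$ is Anosov, its nonwandering set is the whole surface \cite{Newhouse}, and therefore $f$ is Anosov. The smoothness of $h$ now follows from \cite{LMM,Llave}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.higher}]
The first assertion is Lemma~\ref{l.marked} with $\Lambda=M$. Suppose that $h^{-1}$ is H\"older. Then $Df$, regarded on the bundle $(h^{-1})^*TM$, is a H\"older cocycle over $g$. By Kalinin's theorem \cite[Theorem~1.4]{Kalinin}, the exponents of such a cocycle at any ergodic measure are limits of its exponents at periodic orbits. By \eqref{e.data}, the latter are bounded away from zero.
\end{proof}

\subsection{Homotopy classes}

In the next proof $f$ may a priori have measures with zero exponents, so we use Theorem~\ref{t.criterion} directly.

\begin{proof}[Proof of Theorem~\ref{t.homotopy}]
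For $\mu\in\M(\T^2)$, define
\[
\Phi(\mu)=\int\log\norm{Dg|E^u_g}\,d(h_*\mu).
\]
This function is continuous, affine and positive. The hypothesis and Proposition~\ref{p.katok} give $s_1(\mu)=\Phi(\mu)$ for every hyperbolic ergodic $\mu$. Since $f$ preserves area, $s_0=s_2=0$, and the remaining ergodic measures have $s_1=0$. So Theorem~\ref{t.criterion} applies with $u=1$ and $\Lambda=\T^2$. We conclude that the support of every hyperbolic ergodic measure is a hyperbolic set.

Let $m$ be the SRB measure of $g$. It is ergodic, and its entropy equals $\lambda_1(g,m)$. As $h$ is surjective, there is an ergodic measure $\mu$ of $f$ with $h_*\mu=m$. By Ruelle's inequality,
\[
0<\Phi(\mu)=\lambda_1(g,m)=\operatorname{ent}(g,m)\le\operatorname{ent}(f,\mu)\le s_1(\mu)\le\Phi(\mu).
\]
Hence $\mu$ is hyperbolic and satisfies Pesin's entropy formula. By Ledrappier and Young \cite{LY}, its conditional measures on unstable manifolds are equivalent to arc length. Thus the hyperbolic set $\supp\mu$ contains the local unstable manifolds of a dense set of its points, and so of all its points.

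It follows that the local stable manifolds of the points of $\supp\mu$ cover an open neighborhood $V$ of $\supp\mu$. Every recurrent point of $V$ then lies in $\supp\mu$. Recurrent points are dense, because $f$ preserves area. So $\supp\mu$ is open and closed, and $f$ is Anosov.

By \cite{Franks,Newhouse}, both $f$ and $g$ are now conjugate to the same hyperbolic automorphism, by homeomorphisms homotopic to the identity. In these coordinates $h$ commutes with the automorphism and is homotopic to the identity, so it is a translation. Thus $h$ is a homeomorphism. If $g$ preserves area, the negative exponents agree as well, and \cite{LMM,Llave} gives the last assertion.
\end{proof}

\section{Questions}\label{s.questions}

In the proof of Theorem~\ref{t.surface}, semicontinuity pushes both exponents away from zero. This fails for intermediate exponents. For example, it does not prevent periodic measures with exponents $(2,1,-3)$ from converging to a measure with exponents $(3,0,-3)$.

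\begin{question}
Can the second alternative of Theorem~\ref{t.higher} occur?
\end{question}

In Theorem~\ref{t.homotopy}, area preservation rules out ergodic measures with exactly one zero exponent. For such measures we cannot verify hypotheses (a) and (b) of the criterion.

\begin{question}
Let $f$ be a smooth diffeomorphism of $\T^2$, homotopic to an Anosov diffeomorphism $g$, and suppose that the Franks semiconjugacy satisfies \eqref{e.data}. Must $f$ be Anosov?
\end{question}

\appendix

\section{Proof of the closing lemma}\label{s.closing}

\begin{proof}[Proof of Lemma~\ref{l.closing}]
Each $y_i$ is the image of a good point under $f^{\pm\rho(i)}$. By \eqref{e.frames},
\[
\norm{L_{y_i}}\le2\qquad\text{and}\qquad\norm{L_{y_i}^{-1}}\le C_1e^{10\beta\rho(i)}.
\]
Consider the charts $\Psi_y=\exp_y\circ L_y$, and write
\[
G_i=\Psi_{y_{i+1}}^{-1}\circ f\circ\Psi_{y_i}=(A^u_{y_i}\oplus A^s_{y_i})+N_i
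\]
on the ball $\mathcal B_i=\{|v|\le re^{-\chi\rho(i)}\}$, where $r>0$ is small.

Suppose first that $i+1\notin\mathcal J$. Then $N_i(0)=0$ and $DN_i(0)=0$. Since $Df$ is H\"older and $10\beta=\alpha\chi$, on $\mathcal B_i$ we have
\[
\norm{DN_i}\le C_2\,e^{10\beta\rho(i)}\bigl(re^{-\chi\rho(i)}\bigr)^\alpha=C_2r^\alpha,
\]
where $C_2$ does not depend on the cycle.

Suppose now that $i+1\in\mathcal J$. The map $\Psi_{fy_i}^{-1}\circ f\circ\Psi_{y_i}$ satisfies the same estimate, and its derivative is uniformly bounded because $fy_i$ is good. To obtain $G_i$ we compose it with $\Psi_{y_{i+1}}^{-1}\circ\Psi_{fy_i}$. The frames of good points lie in a compact set, so this change of charts tends to the identity in $C^1$, uniformly as $\delta\to0$.

In both cases, therefore,
\[
|N_i(0)|\le\omega(\delta),\qquad\sup_{\mathcal B_i}\norm{DN_i}\le\eta:=C_2r^\alpha+\omega(\delta),
\]
where $\omega(\delta)\to0$ as $\delta\to0$, and $N_i(0)=0$ unless $i+1\in\mathcal J$.

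On families $v=(v_i)_{i\in\Z/T\Z}$, use the norm $\norm v=\max_ie^{\chi\rho(i)}|v_i|$. For $\norm v\le r$, define $\Theta v$ by
\[
(\Theta v)^u_i=(A^u_{y_i})^{-1}\bigl(v^u_{i+1}-N^u_i(v_i)\bigr),\qquad(\Theta v)^s_{i+1}=A^s_{y_i}v^s_i+N^s_i(v_i).
\]
Since $|\rho(i+1)-\rho(i)|\le1$, estimate \eqref{e.blocks} shows that $\Theta$ has Lipschitz constant at most $e^\chi(e^{-2\chi}+\eta)$, and that $\norm{\Theta0}\le e^\chi\omega(\delta)$. Choosing first $r$ and then $\delta$ small, we make $\Theta$ a contraction of the ball $\{\norm v\le r\}$ into itself.

Its fixed point satisfies $G_i(v_i)=v_{i+1}$. Hence $p=\Psi_{y_0}(v_0)$ is fixed by $f^T$, and $d(f^ip,y_i)\le2re^{-\chi\rho(i)}$. For small $r$ this is the required estimate, and $p\in\Lambda$ by local maximality.

Finally, each $DG_i(v_i)$ is within $\eta$ of a matrix satisfying \eqref{e.blocks}. For small $\eta$ it preserves and expands the cone $\{|w^s|\le|w^u|\}$, and its inverse preserves and expands the cone $\{|w^u|\le|w^s|\}$. So $p$ is hyperbolic of index $u$.
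\end{proof}

\end{document}
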